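\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Cor}[equation]{Corollary}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{Rmk}[equation]{Remark}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\cP}{\mathcal P}

\title{Nonvanishing of Self-Dual Twists}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{\bf Introduction}

A basic problem about an automorphic L-function is to find a twist of it which does not vanish at the central point. The fewer twists one allows, the harder this is. Let $\pi$ be a unitary cuspidal representation of $\GL_N$ over a number field $F$. Blomer, Li and Miller \cite[\S 1.3]{BLM} raised the following question (for $F=\Q$):
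\begin{quote}
Given $M<N$, is there a \emph{self-dual} cuspidal representation $\sigma$ of $\GL_M$ such that $L(1/2,\pi\times\sigma)\ne0$?
\end{quote}
For $M=1$ this is the problem of quadratic twists, which has been treated for $N\le3$ (see \cite{FH, HK}). For $M=2$, one has the following results of Li \cite{Li} and of Blomer--Li--Miller \cite{BLM} respectively.

\begin{Thm}\label{T:known}
Let $F=\Q$.

(i) If $\pi$ comes from a Maass form for $\SL_3(\Z)$, then infinitely many Maass forms $\sigma$ for $\SL_2(\Z)$ satisfy $L(1/2,\sigma)\,L(1/2,\pi\times\sigma)\neq0$.

(ii) If $N=4$ and $\pi$ is self-dual and unramified at all finite places, then infinitely many Maass forms $\sigma$ for $\SL_2(\Z)$ satisfy $L(1/2,\pi\times\sigma)\neq0$.
\end{Thm}

More is known when $\sigma$ need not be self-dual. Radziwi\l\l\ and Yang \cite{RY} treat $(N,M)=(4,1)$, while Jana--Nunes \cite{JN} and Yang \cite{Y} treat $M=N-1$. In another direction, when $\pi$ is itself self-dual, one can use periods on classical groups, as in \cite{GJR}. As far as we know, there is no pair $(N,M)$ with $N\ge4$ for which the question above has been answered for all $\pi$.
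\vskip 5pt

In this paper we answer it for the pairs $(2n+1,2n)$ and $(2n+2,2n)$, for every $n\geq 1$ and every $\pi$. A cuspidal representation of $\GL_{2n}$ is called \emph{symplectic} if its central character is trivial and its partial exterior square L-function has a pole at $s=1$. Such a representation is self-dual.

\begin{Thm}\label{T:intro}
Let $F$ be a number field, $n\ge1$ and $N\le 2n+2$. For every unitary cuspidal representation $\pi$ of $\GL_N$ over $F$, there are infinitely many symplectic cuspidal representations $\sigma$ of $\GL_{2n}$ for which the complete L-function $L(s,\pi\times\sigma)$ is nonzero at $s=1/2$.
\end{Thm}

There is no hypothesis on the ramification, central character, temperedness or self-duality of $\pi$. The full result, Theorem \ref{T:main}, treats several $\pi$ at once and imposes local conditions on $\sigma$. It contains an analog of Theorem \ref{T:known}(i) in every rank.
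\vskip 5pt

To describe the proof, suppose $N=2n+2$. Jacquet and Shalika \cite{JS2} attach to $\phi\in\pi$ a Fourier coefficient $f_\phi$, which is a function on $\GL_{n+1}$. We show that the period of $f_\phi$ over $\GL_n$ is, after a partial Fourier transform of $\phi$, a weighted sum of the values $L(1/2,\pi\times\sigma)$ over symplectic $\sigma$. Its period over the mirabolic subgroup is essentially $L(1,\pi,\wedge^2)$, which is not zero. We compare the two periods by integrating $f_\phi$ against a product of two mirabolic Eisenstein series.

Products of such series occur in the study of second moments \cite{Bl, DJN}. In \cite{JN}, too, the main term is a degenerate period, and a supercuspidal place removes the continuous spectrum. Our comparison requires no estimate for a dual moment, which is why no bound towards the Ramanujan conjecture is assumed. The sections are arranged as follows.
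\vskip 5pt

\begin{itemize}
\item \S\ref{S:prelim} fixes notation and recalls the exchange of roots.
\item \S\ref{S:levi} compares the Levi and mirabolic periods of an arbitrary rapidly decreasing function (Proposition \ref{P:compare}).
\item \S\ref{S:local} constructs the local vectors we need.
\item \S\ref{S:global} relates the two periods of $f_\phi$ to L-functions (Propositions \ref{P:levi} and \ref{P:mira}).
\item \S\ref{S:main} states and proves the main theorem, and says which cases it leaves open.
\end{itemize}

\section{\bf Preliminaries}\label{S:prelim}

\subsection{\bf Fields and groups}
Let $\A$ be the adele ring of $F$ and let $\psi$ be the standard character of $F\backslash\A$, so that $\psi_v$ is trivial on $\mathcal O_v$ for finite $v$. Put $G_r=\GL_r$, embedded in the upper left corner of $G_{r+1}$. Let $K_r$ be the standard maximal compact subgroup, $N_r$ the upper unipotent subgroup and $P_r=G_{r-1}\ltimes U_r$ the mirabolic subgroup. The standard generic character of $N_r$ is also written $\psi$.

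For an $F$-group $L$ we put $[L]=L(F)\backslash L(\A)$, with volume $1$ if $L$ is unipotent. The sign $\doteq$ means equality up to a nonzero constant. A dot denotes right translation, or right convolution by a function. We use the height $\|g\|=\prod_v\max_{i,j}(|g_{ij}|_v,|(g^{-1})_{ij}|_v)$. Cuspidal representations are unitary, and L-functions are complete unless a set of omitted places is shown. Throughout,
\[ n\ge1,\qquad m=n+1,\qquad H=G_m,\qquad G=G_{2m}. \]

\subsection{\bf Shalika subgroups}\label{SS:shalika}
Identify $M_{2r}$ with $M_r\otimes M_2$, so that $X\otimes E_{ab}$ has the entry $X_{ij}$ in position $(2i-2+a,2j-2+b)$. For $X\in M_r$ and $h\in G_r$, put
\[ x(X)=1+X\otimes E_{12},\qquad \Delta h=h\otimes 1_2 . \]
The Shalika subgroup $S_r\subset G_{2r}$ consists of the products $x(X)\Delta h$, and it has the character $\theta(x(X)\Delta h)=\psi(\tr X)$. Note that $S_n\subset S_m$. We shall use two facts.
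\begin{itemize}
\item A cuspidal representation of $G_{2n}$ with trivial central character is symplectic if and only if the Shalika period $\int_{\A^\times\backslash[S_n]}\varphi\,\theta^{-1}$ is nonzero on it \cite[\S 8]{JS2}.
\item At a finite place, an irreducible representation with a nonzero Shalika functional, i.e.\ an $(S_r,\theta)$-equivariant one, is self-dual \cite{JR}. Its central character is clearly trivial.
\end{itemize}

\subsection{\bf The representation $\Pi$}\label{SS:Pi}
Let $\pi_1,\dots,\pi_r$ be pairwise non-isomorphic cuspidal representations of $G_{d_1},\dots,G_{d_r}$, with $\sum d_i=2m$. For a set $I$ of indices, put $d_I=\sum_{i\in I}d_i$ and let $\Pi_I$ be the smooth representation of $G_{d_I}(\A)$ unitarily induced from $\bigotimes_{i\in I}\pi_i$. It is irreducible, and its local components are unitary and generic. When $I$ is the set of all indices, we write $\Pi$ for it and $\omega$ for its central character.

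We realize $\Pi$ by Eisenstein series, which are holomorphic on the unitary axis (see \cite{MW}, and \cite{La} for smooth sections). As $\pi_i\not\cong\pi_j$, the partial L-functions of $\pi_i\times\pi_j^\vee$ are finite and nonzero at $s=1$. Hence the Whittaker coefficient $W_\phi=\prod_vW_{\phi_v}$ is nonzero on $\Pi$ \cite{Sh1}.

For $1\le k\le n$, let $Q_k\subset H$ and $\bQ_k\subset G$ be the standard parabolic subgroups of types $(k,m-k)$ and $(2k,2m-2k)$. The constant term of $\phi\in\Pi$ along $\bQ_k$ is
\begin{equation}\label{E:const}
\phi_{\bQ_k}=\sum_{d_I=2m-2k}\phi_I ,
\end{equation}
where $\phi\mapsto\phi_I$ is an intertwining map $\Pi\to\Ind_{\bQ_k}^G(\Pi_{I^c}\otimes\Pi_I)$, followed by the automorphic realization of $\Pi_{I^c}\otimes\Pi_I$.

We also recall the approximation by constant terms \cite[I.2.10]{MW}. There is a $c$, depending only on $\Pi$, with the following property. If $Q$ is a maximal $F$-parabolic subgroup of $G$ with nilradical $\mathfrak n_Q$, and the finite part of $g$ stays in a compact set, then
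\begin{equation}\label{E:approx}
|\phi(g)-\phi_Q(g)|\ll_{\phi,A}\|g\|^c\cdot\|\Ad(g_\infty^{-1})|_{\mathfrak n_Q}\|^A\qquad\text{for all integers $A\geq 1$.}
\end{equation}
Indeed, $X\mapsto\phi(\exp(X)g)$ is a function on a fixed torus with mean $\phi_Q(g)$, and the right side bounds its derivatives of order $A$.

\subsection{\bf Exchange of roots}\label{SS:exchange}
The following device is due to Ginzburg, Rallis and Soudry \cite[\S 7.1]{GRS}. Let $C$, $Y$, $Z$ be unipotent subgroups of $G$, the last two abelian, and let $\psi_C$ be a character of $[C]$. Suppose that $Y$ and $Z$ normalize $(C,\psi_C)$, that $[Y,Z]\subset C$, and that
\[ \psi_C(y\zeta y^{-1}\zeta^{-1})=\psi(\langle y,\zeta\rangle) \]
for a perfect pairing $\langle\ ,\ \rangle$ of $Y$ with $Z$. Put
\[ \phi^{CY}(g)=\int_{[Y]}\int_{[C]}\phi(cyg)\,\psi_C^{-1}(c)\,dc\,dy, \]
and define $\phi^{CZ}$ in the same way. We say that $\phi$ \emph{matches} $\phi'$, in $\Pi$ or in $\Pi_v$, if
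\[ \phi=\sum_j\xi_j\cdot\phi_j\qquad\text{and}\qquad\phi'=\sum_j\hat\xi_j\cdot\phi_j \]
for finitely many vectors $\phi_j$ and Schwartz functions $\xi_j$ on $Z$. Here $\hat\xi(y)=\int_Z\xi(\zeta)\psi(\langle y,\zeta\rangle)\,d\zeta$. By the Dixmier--Malliavin theorem \cite{DM}, either one of $\phi$ and $\phi'$ can be prescribed.

\begin{Lem}\label{L:exchange}
Suppose that $\phi$ matches $\phi'$.

(i) If a continuous linear form $\lambda$ on $\Pi$ or $\Pi_v$ satisfies $\lambda\circ(y\zeta)=\psi(\langle y,\zeta\rangle)\,\lambda\circ y$ for all $y$ and $\zeta$, then $\int_Y\lambda(y\cdot\phi)\,dy$ converges absolutely to $\lambda(\phi')$.

(ii) If $l\in G(\A)$ normalizes $Y$, $Z$ and $(C,\psi_C)$, then $\phi^{CY}(l)=\delta_Y(l)\,(\phi')^{CZ}(l)$, where $\delta_Y(l)$ is the modulus of $\Ad(l)$ on $Y(\A)$.
\end{Lem}

\begin{proof}
Part (i) holds because $\lambda(y\cdot(\xi_j\cdot\phi_j))=\hat\xi_j(y)\lambda(y\cdot\phi_j)$. For (ii), Fourier expansion along $[Z]$ shows that the $(C,\psi_C)$-coefficient of $\phi$ at $g$ is $\sum_{y\in Y(F)}\phi^{CZ}(yg)$. So
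\[ \phi^{CY}(l)=\int_{Y(\A)}\phi^{CZ}(yl)\,dy=\delta_Y(l)\int_{Y(\A)}\phi^{CZ}(ly)\,dy, \]
and (i) applies.
\end{proof}

Our main examples are as follows. Divide $M_m$ into blocks of sizes $k$ and $m-k$, and put
\begin{align*}
C_k&=\{x(X):\ X\text{ is block upper triangular}\},\qquad\psi_C=\theta,\\
Y_k&=\{x(X):\ X\text{ lies in the lower left block}\},\\
Z_k&=\{\zeta_B=1+B\otimes E_{22}:\ B\text{ lies in the upper right block}\}.
\end{align*}
Since $x(X)\zeta_B=\zeta_B\,x(X+XB)$, the hypotheses hold with the pairing $\tr(XB)$. These groups are normalized by $\Delta(G_k\times G_{m-k})$. \emph{Unless we say otherwise, matching refers to $(C_n,Y_n,Z_n)$.} If $\Pi_v$ and $\psi_v$ are unramified, the normalized spherical vector $\phi_v^\circ$ matches itself.

\section{\bf Levi Periods and Mirabolic Periods}\label{S:levi}

\subsection{\bf The two periods}
Let $\mathcal C_\omega$ be the space of smooth functions on $[H]$ with central character $\omega$, all of whose right derivatives decrease rapidly modulo the center. For $f\in\mathcal C_\omega$, put $f^\iota(g)=f({}^tg^{-1})$ and
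\[ \cP(z,f)=\int_{[G_n]}f(h)\,|\det h|^z\,dh,\qquad
\Lambda(z,f)=\int_{[G_n]}\int_{[U_m]}f(uh)\,|\det h|^z\,du\,dh. \]
The function $f$ is bounded. It decays rapidly on $P_m(\A)$ as $|\det|\to\infty$, and on $G_n(\A)$ also as $|\det|\to0$. So $\cP(z,f)$ is entire and $\Lambda(z,f)$ converges for $\Re z>0$. Moreover,
\begin{equation}\label{E:equiv}
\Lambda(z,p\cdot f)=|\det p|^{-z}\Lambda(z,f)\qquad\text{for $p\in P_m(\A)$.}
\end{equation}

\subsection{\bf A double Eisenstein series}
Let $\Phi$ be a Schwartz function of a row vector $x\in\A^m$ and a column vector $y\in\A^m$. For $\Re a,\Re b>0$, put
\[ \mathcal E(g)=|\det g|^{a-b}\int_{[G_1]^2}\ \sum_{x,y\in F^m\setminus\{0\}}\Phi(t_1xg,\,t_2g^{-1}y)\,\omega(t_1)|t_1|^{m(1+a)}|t_2|^{m(1+b)}\,dt_1\,dt_2 \]
and
\[ I(a,b;f,\Phi)=\int_{\A^\times\backslash[H]}f(g)\,\mathcal E(g)\,dg. \]
If $\Phi=\Phi_1\otimes\Phi_2$, then $\mathcal E(g)$ is the product $E(g,\Phi_1,1+a,\omega)\,E({}^tg^{-1},\Phi_2,1+b,1)$ of two mirabolic Eisenstein series.

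By \cite[I, \S4]{JS1}, the series $E(g,\Phi_1,s,\omega)$ continues meromorphically as a function of moderate growth. Its poles are simple and occur only where $\omega|\cdot|^{ms}$ is $1$ or $|\cdot|^m$. For $\omega=1$, its residue at $s=1$ is a fixed nonzero multiple of $\int\Phi_1$. The estimates are continuous in $\Phi_1$, and every $\Phi$ is an absolutely convergent series of pure tensors. So for every $\Phi$, the function
\begin{equation}\label{E:entire}
p(a)\,b(b+1)\,I(a,b;f,\Phi)
\end{equation}
is entire. Here $p$ is a polynomial with simple roots, depending only on $\omega$, and $p(0)=0$ exactly when $\omega=1$.

Let $e=(0,\dots,0,1)$. Taking the residue in $b$ and unfolding the remaining series, we get for $\Re a>0$
\begin{equation}\label{E:residue}
\operatorname*{Res}_{b=0}I(a,b;f,\Phi)\doteq\int_{P_m(F)\backslash H(\A)}f(g)\,|\det g|^{1+a}\int_{\A^m}\Phi(eg,y)\,dy\,dg .
\end{equation}

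\subsection{\bf Comparison of the periods}

\begin{Prop}\label{P:compare}
For $f\in\mathcal C_\omega$, the function $\Lambda(z,f)$ continues meromorphically to $\C$. Let $\Sigma$ be a finite set of places, containing the archimedean ones, such that $f$ is fixed by $K_{m,v}$ for $v\notin\Sigma$. Suppose that, for some integer $\kappa\ge1$,
\[ \cP(z,g\cdot f)=O(z^\kappa)\quad\text{at $z=0$, for all $g\in H(\A^\Sigma)$.} \]

(i) If $\omega\ne1$, then $\Lambda(z,f)=O(z^\kappa)$.

(ii) If $\omega=1$, then $\Lambda(z,f)$ and $\Lambda(z,f^\iota)$ are $O(z^{\kappa-1})$, and $\Lambda(0,f)=-\Lambda(0,f^\iota)$.
\end{Prop}

\begin{proof}
By \cite{DM}, $f$ is a finite sum $\sum_j\mu_j\cdot f_j$ with $\mu_j\in C_c^\infty(\SL_m(F_\Sigma))$ and with $f_j\in\mathcal C_\omega$ spherical outside $\Sigma$. The map $g\mapsto(eg,g^{-1}\,{}^te)$ identifies both $G_n\backslash H$ and $\SL_n\backslash\SL_m$ with the quadric $xy=1$. Let $\bar\mu_j$ be the push-forward of $\mu_j$ to this quadric. Fix a nonzero $\eta\ge0$ in $C_c^\infty(F_\Sigma^\times)$, and put
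\[ \Phi_{j,\Sigma}(x,y)=\eta(xy)\,\bar\mu_j\big(x,\,y/(xy)\big),\qquad\tilde\eta(b)=\int_{F_\Sigma^\times}\eta(t)|t|^{m(1+b)}\,d^\times t. \]
Let $\Phi^\Sigma$ be the characteristic function of the integral points outside $\Sigma$, and set
\[ J(a,b)=\sum_jI(a,b;f_j,\Phi_{j,\Sigma}\otimes\Phi^\Sigma). \]

Only pairs with $xy\ne0$ contribute to $\mathcal E$. Up to scaling $y$, these form one $H(F)$-orbit, with stabilizer $G_n(F)$. We unfold this orbit, absorb $t_1$ into the center, and carry out the integration at $\Sigma$ over $\SL_n\backslash\SL_m$. For $\Re a,\Re b>0$, this gives
\[ J(a,b)\doteq\tilde\eta(b)\int_{G_n(\A^\Sigma)\backslash H(\A^\Sigma)}\cP(a-b,g\cdot f)\,|\det g|^{a-b}\,w_b(g)\,dg, \]
where $w_b(g)=\int_{(\A^\Sigma)^\times}\Phi^\Sigma(eg,tg^{-1}\,{}^te)|t|^{m(1+b)}d^\times t$. The convergence is absolute and locally uniform. By hypothesis, $J$ therefore vanishes to order at least $\kappa$ along $a=b$ in this region. By (\ref{E:entire}) and analytic continuation, we have near the origin
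\begin{equation}\label{E:divisible}
J(a,b)=\frac{(a-b)^\kappa}{a^\epsilon\,b}\,J_0(a,b)
\end{equation}
with $J_0$ holomorphic. Here $\epsilon=1$ if $\omega=1$, and $\epsilon=0$ otherwise.

We now compute the residue by (\ref{E:residue}), integrating over $[P_m]$ first. The places outside $\Sigma$ give $L^\Sigma(m(1+a),\omega)$, by the Iwasawa decomposition. At $\Sigma$, the quantity $\Lambda(a,g\cdot f_j)|\det g|^a$ depends only on $x=eg$, and it is integrated against $\Phi_{j,\Sigma}(x,y)\,dx\,dy$. In the coordinates $(x,y)=(eg,tg^{-1}\,{}^te)$ with $g\in\SL_n\backslash\SL_m$, we have $dx\,dy\doteq|t|^md^\times t\,dg$. Summing over $j$, we obtain
\[ \operatorname*{Res}_{b=0}J(a,b)=c_0\,\tilde\eta(0)\,L^\Sigma(m(1+a),\omega)\,\Lambda(a,f) \]
with $c_0\ne0$. This identity does not use the hypothesis on $\cP$, so it continues $\Lambda(a,f)$ for every $f$.

If $\omega=1$, the involution $g\mapsto{}^tg^{-1}$ interchanges the two Eisenstein series, and the same computation gives
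\[ \operatorname*{Res}_{a=0}J(a,b)=c_0\,\tilde\eta(b)\,\zeta_F^\Sigma(m(1+b))\,\Lambda(b,f^\iota). \]
Since $m\ge2$, the value $L^\Sigma(m,\omega)$ is finite and nonzero. Both assertions follow on comparing these residues with (\ref{E:divisible}).
\end{proof}

\section{\bf Local Periods}\label{S:local}

In this section $v$ is a place of $F$, and groups stand for their $F_v$-points.

\subsection{\bf Jacquet--Shalika integrals}
For $\phi'\in\Pi_v$ and $\Re z$ large, put
\[ \beta_v(z,\phi')=\int_{(N_{2n}\cap S_n)\backslash S_n}W_{\phi'}(s)\,\theta^{-1}(s)\,|\det s|^{(z-1)/2}\,ds. \]
Let $\bar{\mathfrak n}_r$ be the space of strictly lower triangular matrices in $M_r$. For finite $v$ and $\phi\in\Pi_v$, put
\[ \alpha_v(z,\phi)=\int_{N_n\backslash G_n}\int_{\bar{\mathfrak n}_m}W_\phi(x(X)\Delta h)\,|\det h|^z\,dX\,dh. \]
Up to a constant, this is the exterior square integral of \cite[\S7]{JS2} at $s=1+z$, for a Schwartz function supported near $e$. As $\Pi_v$ is unitary, it converges absolutely in an open half plane containing $z=0$ \cite[\S7.1]{JS2}. The outer integral can be written as one over $N_m\backslash P_m$, so
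\begin{equation}\label{E:locequiv}
\alpha_v(z,\Delta p\cdot\phi)=|\det p|^{-z}\alpha_v(z,\phi)\qquad\text{for $p\in P_m$.}
\end{equation}

We have $x(\bar{\mathfrak n}_m)=x(\bar{\mathfrak n}_n)Y_n$ and $\delta_{Y_n}(\Delta h)=|\det h|^{-1}$. Lemma \ref{L:exchange}(i) applies to the forms $\phi\mapsto W_\phi(s)$ for $s\in S_n$, and it yields
\begin{equation}\label{E:alphabeta}
\alpha_v(z,\phi)\doteq\beta_v(z,\phi')\qquad\text{if $\phi$ matches $\phi'$.}
\end{equation}
If $\Pi_v$ and $\psi_v$ are unramified, then \cite[\S7.2]{JS2} and the Iwasawa decomposition give, for the usual measures,
\begin{equation}\label{E:unram}
\alpha_v(z,\phi_v^\circ)=\beta_v(z,\phi_v^\circ)=\frac{L(1+z,\Pi_v,\wedge^2)}{L(m(1+z),\omega_v)}.
\end{equation}
This is finite and nonzero at $z=0$.

\subsection{\bf Test vectors}
The Kirillov model of $\Pi_v$ contains $C_c^\infty(N_{2m}\backslash P_{2m},\psi)$; see \cite{BZ} for finite $v$, and \cite[Prop.~5]{J2} and \cite{Ke} for infinite $v$. Hence every $\xi\in C_c^\infty(N_{2n}\backslash G_{2n},\psi)$ is the restriction of some $W_{\phi'}$. For finite $v$, let $\Pi_v^\circ$ be the $P_{2m}$-submodule of $\Pi_v$ corresponding to $C_c^\infty(N_{2m}\backslash P_{2m},\psi)$. It has zero image in the Jacquet module along any proper standard parabolic subgroup.

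We call a supercuspidal representation $\tau$ of $G_{2n}$ symplectic if its L-parameter is symplectic. Such $\tau$ exist at every finite place. By \cite{KR, He}, some Jacquet--Shalika integral of $\tau$ then has a pole at $s=0$.

\begin{Lem}\label{L:test}
There is a $\phi'\in\Pi_v$, with $\beta_v(z,\phi')$ entire and nonzero at $z=0$, of each of the following kinds:

(i) $v$ is arbitrary, and the restriction of $W_{\phi'}$ to $G_{2n}$ is right $K_{2n}$-invariant;

(ii) $v$ is finite, $\tau$ is a given symplectic supercuspidal representation, and $\phi'$ lies in the Bernstein component of $\tau$ in the $G_{2n}$-module $\Pi_v^\circ$.
\end{Lem}

\begin{proof}
Modulo $N_{2n}\cap S_n$, every element of $S_n$ has the form $s=\Delta b\,x(X)\Delta k$, with $b\in G_n$ diagonal, $X\in\bar{\mathfrak n}_n$ and $k\in K_n$. We take $b$ positive if $v$ is infinite. For such $s$ we have $\theta(s)=1$. Let $t(s)$ be the diagonal part of $s$ in the Iwasawa decomposition of $G_{2n}$.

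The last row of $\Delta b\,x(X)$ has norm $|b_n|$, and the exterior product of its last two rows has norm $|b_n|^2\,\|(1,X_{n,1},\dots,X_{n,n-1})\|$. So $t(s)$ controls $b_n$ and the last row of $X$. We remove that row by a right translation and argue by induction on $n$, with the following conclusions.
\begin{itemize}
\item If $t(s)$ stays in a compact set, so does $(b,X)$.
\item If $v$ is finite and $s\in N_{2n}K_{2n}$, then $s\in K_{2n}$.
\item If $v$ is infinite and $t(s)\to1$, then $(b,X)\to(1,0)$.
\end{itemize}
By the first of these, $\beta_v(z,\phi')$ is entire whenever $\xi=W_{\phi'}|_{G_{2n}}$ has compact support modulo $N_{2n}$.

For (i) with $v$ finite, take $\xi(uk)=\psi(u)$ on $N_{2n}K_{2n}$ and $\xi=0$ elsewhere. The integrand of $\beta_v$ is then $1$ on its support. For $v$ infinite, take $\xi(utk)=\psi(u)\eta(t)$, where $\eta\ge0$ is a bump function with small support around $t=1$. The integrand then has positive real part wherever it is nonzero.

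For (ii), recall that the Whittaker functions $W$ of $\tau$ have compact support modulo $F_v^\times N_{2n}$. A pole of a Jacquet--Shalika integral at $s=0$ can thus come only from the Tate integral over the center. Its residue is a multiple of $\int_{F_v^\times(N_{2n}\cap S_n)\backslash S_n}W\theta^{-1}$, so this integral is nonzero for some $W$. Take for $\xi$ the product of $W$ with the characteristic function of a suitable level set of $|\det|$. Then $\xi$ lies in the Bernstein component of $\tau$. Lift it to $\Pi_v^\circ$ and project the lift to that component.
\end{proof}

\subsection{\bf Boundary maps}
This subsection is needed only when $\Pi$ is not cuspidal. Let $v$ be finite, with uniformizer $\varpi$ and residue field of order $q$. Assume that $\Pi_v$ and $\psi_v$ are unramified. Let $I$ be a set of indices with $d_I=2m-2k$, where $1\le k\le n$, and identify $\Pi_v$ with $\Ind_{\bQ_k}^G(\Pi_{I^c,v}\otimes\Pi_{I,v})$.

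Let $V$ be the space of $(x(M_k)\times x(M_{m-k}),\theta)$-coinvariants of $\Pi_{I^c,v}\otimes\Pi_{I,v}$. It is a $G_k\times G_{m-k}$-module through $\Delta$. Writing ${\rm pr}$ for the projection to $V$, define
\[ (T_I\phi)(g)=\int_{Y_k}{\rm pr}\,\phi(y\,\Delta g)\,dy\qquad\text{for $\phi\in\Pi_v$ and $g\in H$.} \]
The integrand has compact support, because ${\rm pr}\,\phi(y\zeta)=\psi(\langle y,\zeta\rangle)\,{\rm pr}\,\phi(y)$ for $\zeta\in Z_k$. On $\Delta(G_k\times G_{m-k})$ we have $\delta_{\bQ_k}^{1/2}=\delta_{Q_k}^2$ and $\delta_{Y_k}=\delta_{Q_k}^{-1}$. Conjugation by the unipotent radical of $Q_k$ changes $y$ by an element of $C_k$ of trace zero. So $T_I$ is an $H$-map
\[ T_I:\Pi_v\longrightarrow\ind_{Q_k}^H(V\otimes\delta_{Q_k})\qquad\text{(unnormalized induction).} \]

\begin{Lem}\label{L:boundary}
(i) If $\Pi_{I,v}$ has no nonzero Shalika functional, there is a $\phi\in\ker T_I$ with $\alpha_v(0,\phi)\neq0$.

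(ii) If $\Pi_{I,v}$ has trivial central character, there is a $\phi\in\ker T_I$ such that $\alpha_v(z,\phi)$ has a simple zero at $z=0$.
\end{Lem}

\begin{proof}
(i) We first check that $T_I$ is onto. Let $\bar N$ and $\bar{\mathbf N}$ be the unipotent radicals opposite to $Q_k$ and $\bQ_k$. The element $y\,\Delta g$ lies in $\bQ_k\bar{\mathbf N}$ exactly when $g\in Q_k\bar N$. Also, $Y_k\times\Delta\bar N$ is a linear subspace of $\bar{\mathbf N}$. Taking $\phi$ compactly supported in the big cell, we therefore obtain all sections compactly supported in the big cell of $Q_k\backslash H$. The translates of these span the target.

Suppose that $\alpha_v(0,\cdot)$ vanishes on $\ker T_I$. By (\ref{E:locequiv}) and (\ref{E:unram}), the target then has a nonzero $P_m$-invariant linear form. There are two $P_m$-orbits on $Q_k\backslash H$, corresponding to the two $Q_k$-orbits on nonzero row vectors. We apply Frobenius reciprocity to each.
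\begin{itemize}
\item For the closed orbit, the stabilizer contains $G_k$. It acts on densities on the orbit by $|\det|^{m-k-1}$, whereas $\delta_{Q_k}=|\det|^{m-k}$ on $G_k$. An invariant form would give a nonzero $G_k$-map $V\to|\det|^{-1}$. This is impossible, as the center of $G_k$ acts on $V$ by a unitary character.
\item For the open orbit, the stabilizer contains $G_{m-k}$ and acts on densities by $\delta_{Q_k}$. An invariant form would give a nonzero $G_{m-k}$-invariant form on $V$, and so a nonzero Shalika functional on $\Pi_{I,v}$.
\end{itemize}
This proves (i).

(ii) Identify the spherical Hecke algebra of $H$ with the symmetric Laurent polynomials in $x_1,\dots,x_m$. It acts on the spherical vectors of the target through the Hecke algebra of $G_k\times G_{m-k}$. There, $x_1\cdots x_k$ acts by the scalar $c_k=\omega_v(\varpi)q^{-k(m-k)/2}$, since $\Pi_{I^c,v}$ has central character $\omega_v$. Put
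\[ D=\prod_{B\subset\{1,\dots,m\},\ |B|=k}\Big(\prod_{i\in B}x_i-c_k\Big),\qquad\phi=D\cdot\phi_v^\circ. \]
Then $T_I\phi=0$. By (\ref{E:locequiv}), the function $g\mapsto\alpha_v(z,\Delta g\cdot\phi_v^\circ)$ is a spherical vector in the principal series of $H$ with parameters
\[ x_i=q^{z+(m+1-2i)/2}\quad(i\le n),\qquad x_m=\omega_v(\varpi)\,q^{-nz-n/2}. \]
So $\alpha_v(z,\phi)$ is $\alpha_v(z,\phi_v^\circ)$ times the value of $D$ at this point. When $B$ consists of the last $k$ indices, its factor is $c_k(q^{-(m-k)z}-1)$, which has a simple zero at $z=0$. For every other $B$, we have $|\prod_{i\in B}x_i|>|c_k|$ at $z=0$.
\end{proof}

\section{\bf Global Periods}\label{S:global}

Fix disjoint finite sets of places $\Sigma_0$ and $\Sigma_1$. We assume that $\Sigma_0$ contains the archimedean places and those where $\Pi$ ramifies, that $\Sigma_1\ne\varnothing$, and that $\psi$ is unramified outside $\Sigma_0\cup\Sigma_1$. For $v\in\Sigma_1$, fix a symplectic supercuspidal representation $\tau_v$ of $G_{2n}(F_v)$.

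Fix vectors $\phi'_v$ as in Lemma \ref{L:test}(i) for $v\in\Sigma_0$, and as in Lemma \ref{L:test}(ii) for $v\in\Sigma_1$. A \emph{test vector} is a pure tensor $\phi'\in\Pi$ with these components at $\Sigma_0\cup\Sigma_1$ and arbitrary components elsewhere.

\subsection{\bf The Shalika coefficient}
For $\phi\in\Pi$ and $g\in H(\A)$, put
\[ f_\phi(g)=\int_{[M_m]}\phi(x(X)\Delta g)\,\psi^{-1}(\tr X)\,dX. \]
Thus $f_\phi(g)=\phi^{C_kY_k}(\Delta g)$ for every $k$.

\begin{Lem}\label{L:decay1}
Let $\phi$ be a pure tensor. Suppose that for each $I$ with $d_I$ even and $0<d_I<2m$, there is a place $v\notin\Sigma_0\cup\Sigma_1$ with $T_I\phi_v=0$. Then $f_\phi\in\mathcal C_\omega$.
\end{Lem}

\begin{proof}
Let $a={\rm diag}(a_1,\dots,a_m)\in H(F_\infty)$, with real $a_1\ge\dots\ge a_m>0$ of product $1$. Fix $k$, and let $\phi$ match $\phi''$ with respect to $(C_k,Y_k,Z_k)$. By Lemma \ref{L:exchange}(i), for each $I$ in (\ref{E:const}),
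\[ (\phi''_I)^{C_kZ_k}(\Delta a)=\int_{Y_k(\A)}(\phi_I)^{C_kZ_k}(\Delta a\,y)\,dy. \]
At the place $v$ attached to $I$, the integral over $Y_k(F_v)$ is the value of a linear form on $V$ at $(T_I\phi_v)(1)$, so it vanishes. Hence, by Lemma \ref{L:exchange}(ii) and (\ref{E:approx}),
\[ f_\phi(a)=\delta_{Y_k}(\Delta a)\,(\phi''-\phi''_{\bQ_k})^{C_kZ_k}(\Delta a)\ll_A\|a\|^{c'}(a_{k+1}/a_k)^A, \]
with $c'$ independent of $A$. Here we used that $C_kZ_k\subset\bQ_k$. As $k$ is arbitrary, $f_\phi(a)$ decreases rapidly.

The hypothesis is unaffected if we replace $\phi_\infty$ by any smooth vector, or translate $\phi$ by $\Delta H(\A)$. By the uniform boundedness principle, the decay is uniform over translates by a compact subset of $H(\A)$, and it holds for all derivatives. Reduction theory finishes the proof.
\end{proof}

\subsection{\bf The Rankin--Selberg coefficient}
For a test vector $\phi'$, put
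\[ \Psi(g)=\int_{[U_{2m}]}\phi'(ug)\,\psi^{-1}(u)\,du. \]
Fix $w\in\Sigma_1$. Since $\phi'_w\in\Pi_w^\circ$, the constant terms of $\phi'$ along proper standard parabolic subgroups vanish on $P_{2m}(\A)$. The usual Fourier expansion along the mirabolic subgroup therefore applies, and it gives
\begin{equation}\label{E:fourier}
\Psi(p)=\sum_{\gamma\in N_{2n}(F)\backslash G_{2n}(F)}W_{\phi'}(\gamma p)\qquad\text{for $p\in P_{2m}(\A)$.}
\end{equation}

\begin{Lem}\label{L:decay2}
(i) The restriction of $\Psi$ to $[G_{2n}]$ is cuspidal. It and its derivatives decrease rapidly on $[G_{2n}]$, including along the center.

(ii) For all large real $\nu$, the function $|\det g|^\nu\sum_\gamma|W_{\phi'}(\gamma g)|$ is bounded on $G_{2n}(\A)$.
\end{Lem}

\begin{proof}
(i) Cuspidality holds because $\phi'_w$ lies in the component of $\tau_w$. Let $t>0$ be a real scalar, and let $g$ lie in a Siegel set of $G_{2n}(\A)^1$. Cuspidality and uniform moderate growth give $\Psi(tg)\ll_B\|t\|^c\|g\|^{-B}$, with $c$ independent of $B$. It is thus enough to prove that $\Psi(tg)\ll_A\|t\|^{-A}\|g\|^{c(A)}$ for all $A$, and then multiply the two bounds.

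As $\Pi_w$ is unramified, vectors in the component of $\tau_w$ have zero image in its Jacquet modules along $\bQ_n$ and along the opposite parabolic subgroup. In particular, $\phi'_{\bQ_n}$ vanishes on $\bQ_n(\A)$. For $t\ge1$, the bound now follows from (\ref{E:approx}).

For $t\le1$, we use Lemma \ref{L:exchange}(ii). Let $C$ be the root group in position $(2m-1,2m)$. Let $Y$ and $Z$ be the products of those in positions $(i,2m)$ and $(2m-1,i)$ respectively, for $i\le2n$. We get $\Psi=|\det|\cdot(\phi'')^{CZ}$ on $G_{2n}(\A)$ for some $\phi''\in\Pi$. Applying the projector to the component of $\tau_w$ to both sides, we may assume that $\phi''$ lies in that component. Since $CZ$ lies in the parabolic subgroup opposite to $\bQ_n$, the estimate (\ref{E:approx}) for that subgroup gives the bound. The argument uses only the place $w$, so it applies to derivatives as well.

(ii) Let $t(g)$ be the diagonal part of $g$ in the Iwasawa decomposition. By the gauge estimates of \cite{JPSS1} and \cite[\S4]{JS2}, $|W_{\phi'}(g)|$ is bounded by a Schwartz function of $(t_1/t_2,\dots,t_{2n-1}/t_{2n},t_{2n})$ times a fixed power of the absolute value of their product. So for any $A$ we have $|\det g|^\nu|W_{\phi'}(g)|\ll\|t(g)\|^{-A}$ once $\nu$ is large.

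As $[N_{2n}]$ is compact, our function is $\ll\sum_{\gamma\in G_{2n}(F)}\|\gamma g\|^{-A}$. Choose $g$ in its $G_{2n}(F)$-coset so that $\|g\|\le2\|\gamma g\|$ for all $\gamma$. Then $\|\gamma\|\ll\|\gamma g\|^2$, and the sum is $\ll\sum_\gamma\|\gamma\|^{-A/2}$, which is finite for large $A$.
\end{proof}

\subsection{\bf The Levi period}
Let $\mathcal A$ be the set of symplectic cuspidal representations $\sigma$ of $G_{2n}$ such that $\sigma_v$ is spherical for $v\in\Sigma_0$ and is an unramified twist of $\tau_v$ for $v\in\Sigma_1$.

\begin{Prop}\label{P:levi}
Suppose that $L(s,\Pi\times\sigma)$ vanishes to order at least $\kappa$ at $s=1/2$ for every $\sigma\in\mathcal A$. If $\phi$ matches a test vector, then $\cP(z,f_\phi)=O(z^\kappa)$.
\end{Prop}

\begin{proof}
Let $\phi$ match the test vector $\phi'$. We have $C_nZ_n=x(M_n)\ltimes U_{2m}$, so Lemma \ref{L:exchange}(ii) gives
\[ \cP(z,f_\phi)=\int_{[S_n]}\Psi(s)\,\theta^{-1}(s)\,|\det s|^{(z-1)/2}\,ds. \]
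This is the Shalika period of
\[ \Psi_z(g)=\int_{[G_1]}\Psi(tg)\,|\det tg|^{(z-1)/2}\,dt. \]
By Lemma \ref{L:decay2}(i), $\Psi_z$ is an entire family of smooth, rapidly decreasing cuspidal functions on $\A^\times\backslash[G_{2n}]$.

Let $\sigma$ be a symplectic cuspidal representation and $\varphi\in\sigma$, with $\psi^{-1}$-Whittaker function $W_\varphi$. For $\Re z$ large, (\ref{E:fourier}) and Lemma \ref{L:decay2}(ii) give
\[ \int_{\A^\times\backslash[G_{2n}]}\Psi_z\,\varphi=\int_{N_{2n}(\A)\backslash G_{2n}(\A)}W_{\phi'}(g)\,W_\varphi(g)\,|\det g|^{(z-1)/2}\,dg. \]
This is the Rankin--Selberg integral for $G_{2n+2}\times G_{2n}$ at $s=(1+z)/2$. It equals $L((1+z)/2,\Pi\times\sigma)$ times an entire function \cite{JPSS2, J1}. By the choice of $\phi'_v$ for $v\in\Sigma_0\cup\Sigma_1$, it is identically zero unless $\sigma\in\mathcal A$. So it is always $O(z^\kappa)$.

Hence, for $j<\kappa$, the $j$-th derivative of $\Psi_z$ at $z=0$ is orthogonal to all symplectic representations. Its expansion in the cuspidal spectrum converges in all Sobolev norms, and therefore uniformly. By \S\ref{SS:shalika}, its Shalika period is zero.
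\end{proof}

\subsection{\bf The mirabolic period}
For cuspidal $\Pi$, the next result is essentially the unfolding in \cite[\S6]{JS2}. We give a proof which covers Eisenstein series too.

\begin{Prop}\label{P:mira}
Let $\phi$ match a test vector $\phi'$, with $\phi'_v=\phi_v^\circ$ outside a finite set $\Sigma\supset\Sigma_0\cup\Sigma_1$. If $f_\phi\in\mathcal C_\omega$, then
\[ \Lambda(z,f_\phi)\doteq\frac{L^\Sigma(1+z,\Pi,\wedge^2)}{L^\Sigma(m(1+z),\omega)}\prod_{v\in\Sigma}\beta_v(z,\phi'_v). \]
\end{Prop}

\begin{proof}
The hypotheses of \S\ref{SS:exchange} remain true when $C_n$ is replaced by $\Delta U_m\cdot C_n$, with the character $\theta$. So Lemma \ref{L:exchange}(ii) gives, for $\Re z$ large,
\[ \Lambda(z,f_\phi)=\int_{[S_n]}\int_{[U_m]}\Psi(\Delta u\,s)\,du\ \theta^{-1}(s)\,|\det s|^{(z-1)/2}\,ds. \]
Insert (\ref{E:fourier}). The inner integral retains exactly the terms $W_{\phi'}(\gamma s)$ with $\gamma\in\Gamma_n$, where $\Gamma_n$ is the set of matrices in $G_{2n}(F)$ whose last row is zero in the odd columns.

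By Lemma \ref{L:decay2}(ii), we may unfold along the $S_n(F)$-orbits in $N_{2n}(F)\backslash\Gamma_n$. The orbit of $\gamma$ contributes zero unless
\begin{equation}\label{E:relevant}
\psi(\gamma s\gamma^{-1})=\theta(s)\qquad\text{for all $s\in(S_n\cap\gamma^{-1}N_{2n}\gamma)(\A)$.}
\end{equation}
We show by induction on $n$ that only the orbit of $1$ satisfies this.

Using $\Delta G_n(F)$ on the right and $U_{2n}(F)$ on the left, we may assume that $\gamma\in G_{2n-1}(F)$. Let $(r_1,\dots,r_{2n-1})$ be its last row. Apply (\ref{E:relevant}) to $s=x(X)$, with $X$ supported in the last column. We get $r_{2n-1}=1$, and $r_{2i-1}=0$ for $i<n$.

Right multiplication by $x(X)$, with $X\in\bar{\mathfrak n}_n(F)$ supported in the last row, now clears the entries $r_{2i}$. Modulo $N_{2n}(F)$, we may then assume that $\gamma\in G_{2n-2}(F)$. If $n=1$, we are done. If $n>1$, then (\ref{E:relevant}) for $s\in\Delta U_n$ shows that $\gamma\in\Gamma_{n-1}$, and the inductive hypothesis applies.

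The orbit of $1$ contributes $\prod_v\beta_v(z,\phi'_v)$, and (\ref{E:unram}) completes the proof.
\end{proof}

\section{\bf Nonvanishing of Central Values}\label{S:main}

\subsection{\bf The main theorem}
We call a nonempty finite family of cuspidal representations of general linear groups \emph{resonant} if all its members are self-dual, the sum of their degrees is even, and the product of their central characters is trivial.

\begin{Thm}\label{T:main}
Let $\pi_1,\dots,\pi_r$ be cuspidal representations of $\GL_{d_1},\dots,\GL_{d_r}$ over $F$, with $\sum d_i\le2n+2$. Assume that no proper subfamily is resonant. Let $\Sigma_0$ be a finite set of places containing the archimedean ones and those where some $\pi_i$ ramifies. Let $\Sigma_1$ be a finite set of places disjoint from $\Sigma_0$. For $v\in\Sigma_1$, let $\tau_v$ be a symplectic supercuspidal representation of $\GL_{2n}(F_v)$.

Then there are infinitely many symplectic cuspidal representations $\sigma$ of $\GL_{2n}$ such that:
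\begin{enumerate}
\item $\sigma_v$ is spherical for $v\in\Sigma_0$ and is an unramified twist of $\tau_v$ for $v\in\Sigma_1$;
\item $L(1/2,\pi_i\times\sigma)\neq0$ for every $i$.
\end{enumerate}
\end{Thm}

For $r=1$ the hypothesis on subfamilies is empty, and we obtain Theorem \ref{T:intro}. The proof needs one observation about root numbers.

\begin{Lem}\label{L:sign}
If the family $\pi_1,\dots,\pi_r$ is resonant, and $\sigma$ is symplectic and satisfies (1), then $\prod_iL(s,\pi_i\times\sigma)$ has even order at $s=1/2$.
\end{Lem}

\begin{proof}
At each place, the parameters of $\boxplus_i\pi_{i,v}$ and of $\sigma_v$ are self-dual, of even dimension and of trivial determinant. One of the two is a sum of unramified characters, so it has the form $\rho\oplus\rho^\vee$. If $\rho'$ is the other one, the local root number is
\[ \varepsilon(1/2,\rho\otimes\rho',\psi_v)\,\varepsilon(1/2,(\rho\otimes\rho')^\vee,\psi_v)=\det(\rho\otimes\rho')(-1)=1. \]
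The functional equation gives the claim.
\end{proof}

\subsection{\bf Proof of Theorem \ref{T:main}}
It suffices to find one $\sigma$ when $\Sigma_1\neq\varnothing$. Indeed, given finitely many solutions, we get a new one by adding to $\Sigma_1$ a place where all of them are unramified. We may also enlarge $\Sigma_0$ so that $\psi$ is unramified outside $\Sigma_0\cup\Sigma_1$.

For self-dual $\sigma$, the values $L(1/2,\pi_i\times\sigma)$ and $L(1/2,\pi_i^\vee\times\sigma)$ vanish together. Discarding some members, we may thus assume that $\pi_i\not\cong\pi_j$ and $\pi_i\not\cong\pi_j^\vee$ for $i\ne j$. Let $I_0$ be the remaining set of indices.

Now adjoin characters $|\cdot|^{it_j}$ until the total degree is $2m$. Choose the real numbers $t_j$ so that all members are distinct, and so that every subfamily containing a new member has a nontrivial product of central characters. We are then in the setting of \S\ref{SS:Pi} and \S\ref{S:global}. A nonempty $I$ for which $\Pi_I$ is self-dual, of even degree and with trivial central character must be resonant. It must therefore equal $I_0$.

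Suppose that no $\sigma\in\mathcal A$ satisfies (2). Put $\kappa=2$ if $I_0$ is resonant, and $\kappa=1$ otherwise. By Lemma \ref{L:sign}, the hypothesis of Proposition \ref{P:levi} holds with this $\kappa$.
\vskip 5pt

We choose a pure tensor $\phi\in\Pi$ as follows. The places $v_I$ below are distinct and lie outside $\Sigma_0\cup\Sigma_1$.
\begin{itemize}
\item For $v\in\Sigma_0\cup\Sigma_1$, let $\phi_v$ match the fixed vector $\phi'_v$.
\item Let $I$ be non-resonant, with $d_I$ even and $0<d_I<2m$. By strong multiplicity one \cite{JS1}, there are infinitely many places where $\Pi_I$ is not self-dual or has nontrivial central character. Let $v_I$ be one of them, and take $\phi_{v_I}$ from Lemma \ref{L:boundary}(i).
\item If $I_0$ is resonant and $d_{I_0}<2m$, pick one more place $v_{I_0}$, and take $\phi_{v_{I_0}}$ from Lemma \ref{L:boundary}(ii).
\item At all other places, let $\phi_v=\phi_v^\circ$.
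\end{itemize}
Let $\Sigma$ be any finite set containing $\Sigma_0\cup\Sigma_1$ and the $v_I$. By Lemma \ref{L:decay1}, $f_\phi\in\mathcal C_\omega$. For $g\in H(\A^\Sigma)$, the vector $\Delta g\cdot\phi$ matches a test vector. So $\cP(z,g\cdot f_\phi)=O(z^\kappa)$ by Proposition \ref{P:levi}, and Proposition \ref{P:compare} applies to $f_\phi$.

On the other hand, by Shahidi's theorems \cite{Sh1, Sh2}, no factor of
\[ L^\Sigma(s,\Pi,\wedge^2)=\prod_iL^\Sigma(s,\pi_i,\wedge^2)\prod_{i<j}L^\Sigma(s,\pi_i\times\pi_j) \]
vanishes at $s=1$. Proposition \ref{P:mira} and (\ref{E:alphabeta}) now show that
\begin{equation}\label{E:order}
\operatorname{ord}_{z=0}\Lambda(z,f_\phi)\le
\begin{cases}1&\text{if $I_0$ is resonant and $d_{I_0}<2m$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
There are three cases.
\vskip 5pt

(a) Suppose that $\omega\ne1$. The order in (\ref{E:order}) is at most $\kappa-1$, which contradicts Proposition \ref{P:compare}(i).
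\vskip 5pt

(b) Suppose that $\omega=1$ and $\Pi$ is self-dual. Then $I_0$ is resonant, $d_{I_0}=2m$ and $\kappa=2$. Proposition \ref{P:compare}(ii) gives $\Lambda(z,f_\phi)=O(z)$, which contradicts (\ref{E:order}).
\vskip 5pt

(c) Suppose that $\omega=1$ and $\Pi$ is not self-dual. Choose a further place $u$ where $\Pi_u$ is not self-dual, and include it in $\Sigma$. No condition was imposed at $u$, so Proposition \ref{P:compare} still applies when $\phi_u$ is replaced by any vector. Keeping the other components fixed, we obtain a linear form on $\Pi_u$:
\[ \lambda(\phi_u)=\Lambda(0,f_\phi)=-\Lambda(0,f_\phi^\iota). \]
It is nonzero by (\ref{E:order}).

By (\ref{E:equiv}), the first expression is invariant under $\Delta P_m(F_u)$, and the second under $\Delta({}^tP_m)(F_u)$. These two groups generate $\Delta H(F_u)$. By the definition of $f_\phi$, the form $\lambda$ also transforms by $\theta$ under $x(M_m(F_u))$. So $\lambda$ is a nonzero Shalika functional, and $\Pi_u$ is self-dual by \S\ref{SS:shalika}. This contradicts the choice of $u$, and the theorem is proved. \qed

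\subsection{\bf Consequences}

\begin{Cor}
In each of the following cases, infinitely many symplectic cuspidal representations $\sigma$ of $\GL_{2n}$ have the stated property.
\begin{enumerate}
\item For a given cuspidal representation $\pi$ of $\GL_{2n+1}$, one has $L(1/2,\sigma)\,L(1/2,\pi\times\sigma)\ne0$.
\item For given real numbers $t_1,\dots,t_{2n+2}$, one has $L(1/2+it_j,\sigma)\neq0$ for all $j$.
\end{enumerate}
\end{Cor}

\begin{proof}
In (1), the family consists of $\pi$ and the trivial character, and its nonempty proper subfamilies have odd degree. In (2), we may take the $t_j$ distinct. Then at most one of the characters $|\cdot|^{it_j}$ is self-dual.
\end{proof}

\begin{Rmk}
We record what the argument does not give.
\begin{enumerate}
\item It does not bound the ramification of $\sigma$ outside $\Sigma_0\cup\Sigma_1$. In particular, it does not produce twists of level one, as Theorem \ref{T:known} does.
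\item It does not treat families with a proper resonant subfamily. Lemma \ref{L:boundary}(ii) still removes the corresponding boundary term, but the zero it introduces spoils (\ref{E:order}).
\item The question of \cite{BLM} is not settled here for odd $M$, or for $M\le N-3$.
\end{enumerate}
\end{Rmk}

\end{document}
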